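\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linesnumbered,ruled]{algorithm2e}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\cnt}{\mathsf{N}}
\newcommand{\Had}{\mathsf{H}}

\begin{document}
\title{Quantum topological data analysis with and without a spectral gap:\\[0.2em]
\large Betti numbers of arbitrary complexes, and an unconditional exponential advantage}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

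\begin{abstract}
We give quantum algorithms for normalized Betti numbers and persistent Betti numbers that need no promise on the spectrum. For every simplicial complex given by sparse access, the $r$-th normalized Betti number is estimated to additive error $\eps$ with $(r+2)^{\Oh(1/\eps)}$ queries, whatever the size, degrees or spectral gap of the complex. For clique complexes whose simplices can be sampled, this is polynomial time for each fixed $\eps$, in all dimensions. The key step is a degree-independent bound on the number of small singular values of a normalized boundary operator.

We also show that the cost must be exponential in a power of $1/\eps$: any quantum algorithm needs $2^{\Omega(1/\sqrt\eps)}$ queries, already for two-dimensional complexes of bounded degree. Finally, we prove that the quantum advantage for Betti number estimation is exponential in the query model. On gapped complexes with $N$ triangles, $\widetilde\Oh(\log^2N)$ quantum queries suffice where $\widetilde\Omega(N^{1/4})$ classical queries are necessary. An exponential separation also holds in the dense membership-oracle setting of Lloyd, Garnerone and Zanardi. All results concern true Betti numbers, not counts of low-lying eigenvalues.
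\end{abstract}

\tableofcontents

\section{Introduction}
Topological data analysis (TDA) summarizes a data set by the homology of a simplicial complex $K$ built on it. The Betti number $\beta_r$ counts the $r$-dimensional holes of $K$, and persistent Betti numbers count the holes that survive as $K$ grows. The set $S_r^K$ of $r$-simplices is often too large to read, so one asks for an additive estimate of $\beta_r/|S_r^K|$.

Lloyd, Garnerone and Zanardi (LGZ)~\cite{LGZ} obtained such an estimate by phase estimation on the combinatorial Laplacian. Their algorithm has since been sharpened and extended to persistence~\cite{Berry,Hayakawa,McArdle}. Nghiem~\cite{Nghiem} proposed accessing $K$ through its incidence matrices, which removes the cost of searching for simplices, and stated running times polylogarithmic in $|S_r^K|$. That work is our starting point.

The evidence that these algorithms outperform all classical ones is indirect. DQC1-hardness is known for counting low-lying eigenvalues~\cite{GCD,CC}, and there are conditional hardness results for persistence problems~\cite{GSKDH,Lowe,Xin}. Hardness results for Betti numbers themselves concern multiplicative or very small error, and they apply to quantum algorithms too~\cite{SL,CK,SSW}.

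\subsection{Motivation and problem statement}
We use real coefficients, so that $\beta_r=\dim\ker\Delta_r$ for
\begin{equation}
\Delta_r=\partial_{r+1}\partial_{r+1}^\dagger+\partial_r^\dagger\partial_r .
\end{equation}
The \emph{gap} $\gamma$ is the least nonzero eigenvalue of $\Delta_r$. The algorithms above separate the kernel from the rest of the spectrum, and they pay a power of $1/\gamma$ to do so. But $\gamma$ can be exponentially small, even for dense clique complexes~\cite{BMN}, and it is usually unknown. This leaves two questions.
\begin{center}
\emph{What does it cost to estimate Betti numbers when no gap is promised?\\
When a gap is promised, is the exponential speed-up real?}
\end{center}

\subsection{Main results and technical overview}
Algorithms must succeed with probability at least $2/3$. All implied constants are absolute.

\subsubsection{Input model for the simplicial complex}
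\begin{itemize}
\item \textbf{Sparse access.} The simplices of each dimension are numbered, and their number is known. A query names a row or column of $\partial_r$ or $\partial_{r+1}$ and an index $a$. It returns the number of nonzero entries in that line, the location and sign of the $a$-th one, and the index of that entry in the crossing line.
\item \textbf{Membership access.} The complex has $n$ vertices, and a query tells whether a given vertex set is a simplex. This is the LGZ model. For the clique complex of a given graph, a query takes $\poly(n)$ gates.
\end{itemize}
The first model is the sparse-access model of~\cite{Nghiem}, written out to include both the row and the column oracles required by the block-encoding used there~\cite[Lemma 48]{GSLW}. Those oracles and their inverses supply all the listed data in $\Oh(1)$ calls, except for the number of entries, which takes a binary search if it is not provided.

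\begin{problem}[Betti number estimation]\label{prob}
Given $r$, $\eps\in(0,1/2]$ and access to $K$, estimate $\beta_r/|S_r^K|$ to additive error $\eps$.
\end{problem}

\subsubsection{Small singular values of boundary operators}
For $k\ge2$, call $A\in\{0,\pm1\}^{m\times m'}$ a \emph{$k$-incidence matrix} if each column has at most $k$ nonzero entries and any two rows are both nonzero in at most one column. Both $\partial_r$ and $\partial_{r+1}$ qualify with $k=r+2$, because a simplex is the union of any two of its facets. Let $\widehat A$ be $A$ with each nonzero row scaled to unit length.

\begin{lemma}[Few small singular values]\label{lem:count}
For every $k$-incidence matrix $A$ and every integer $\ell\ge1$, we have $\|\widehat A\|\le\sqrt k$, and at most $14\min(m,m')/\ell$ singular values of $\widehat A$ lie in $(0,k^{-2\ell-2})$.
\end{lemma}
\begin{proof}
See Appendix~\ref{app:count}.
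\end{proof}

L\"uck~\cite{Lueck} showed that an integer matrix of bounded norm has few tiny nonzero singular values, and Elek~\cite{Elek} used this principle for complexes of bounded degree. The new feature of Lemma~\ref{lem:count} is that the number of entries in a row plays no role.

\subsubsection{Estimating Betti numbers}
By Lemma~\ref{lem:count}, the bottom of the spectrum need not be resolved. We can filter at a threshold that depends only on $r$ and $\eps$, as in Algorithm~\ref{alg}.

\begin{algorithm}[ht]
\DontPrintSemicolon
\textbf{Input:} Access to $K$, a dimension $r$ and a precision $\eps$.\;
Set $k=r+2$, $\ell=\lceil84/\eps\rceil$ and $\eta=k^{-2\ell-3}$.\;
Block-encode $X_1=\widehat{\partial_r}/\sqrt k$ and $X_2=(\widehat{\partial_{r+1}})^\dagger/\sqrt k$ (Lemma~\ref{lem:block}).\;
For $i=1,2$, obtain an estimate $\nu_i$ of $\dim\ker X_i/|S_r^K|$ using threshold $\eta$ (Lemma~\ref{lem:rank}).\;
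\textbf{Output:} $\nu_1+\nu_2-1$.\;
\caption{Estimating normalized Betti numbers without a gap}\label{alg}
\end{algorithm}

\begin{theorem}[Betti numbers of arbitrary complexes, see Section~\ref{sec:betti}]\label{thm:betti}
For every simplicial complex, a quantum algorithm solves Problem~\ref{prob} at the following cost.
\begin{itemize}
\item \textnormal{(Sparse access)} It uses $(r+2)^{\Oh(1/\eps)}$ queries and $(r+2)^{\Oh(1/\eps)}\operatorname{polylog}(|S_{r-1}^K|+|S_r^K|+|S_{r+1}^K|)$ gates.
\item \textnormal{(Membership access)} It uses $(r+2)^{\Oh(1/\eps)}\poly(n)$ queries and gates, and $\Oh(\eps^{-2})$ uniformly random $r$-simplices.
\end{itemize}
\end{theorem}

\paragraph{Comparison to existing quantum algorithms.}
Theorem 1.1 of~\cite{Nghiem} states the sparse-access running time
\begin{equation}\label{eq:source}
\Oh\Big(r\Lambda^2\eps^{-1/2}\big(\log(|S_r^K||S_{r+1}^K|)+\log^{2.5}(1/\eps)\big)\Big),
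\end{equation}
where $\Lambda$ is the largest norm of a boundary operator. Its derivation, in Section 3.2 of that paper, takes $\gamma$ to be of order one. Theorem~\ref{thm:quantum} below shows that \eqref{eq:source} fails without this hypothesis. Even with it, $\eps^{-1/2}$ has to be corrected to $\eps^{-1}$ (Remark~\ref{rem:eps}).

Theorem~\ref{thm:betti} removes the hypothesis on $\gamma$. It also removes the factor $\Lambda^2$, which is at least the largest number of cofaces of a simplex and can be linear in the size of $K$. The price is the dependence on $\eps$, so when a large gap is known the usual method remains faster (Remark~\ref{rem:gap}).

In the LGZ setting, assume as usual that $|S_r^K|\ge\binom n{r+1}/\poly(n)$, so that simplices can be sampled by rejection. Then Theorem~\ref{thm:betti} gives polynomial time for each fixed $\eps$ and all $r$. To our knowledge, every earlier polynomial-time guarantee in this setting requires a spectral promise.

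\paragraph{Comparison to classical algorithms.}
Elek's tester~\cite{Elek} needs no gap, but it assumes bounded vertex degree, and hence bounded dimension. The algorithm of Apers, Gribling, Sen and Szab\'o~\cite{AGSS} allows any dimension. For general complexes it takes time $n^{\Oh(\sqrt{\kappa}\log(1/\eps))}$, where $\kappa=\|\Delta_r\|/\gamma$.

\subsubsection{Estimating persistent Betti numbers}
\begin{theorem}[Persistent Betti numbers of arbitrary pairs, see Section~\ref{sec:pers}]\label{thm:pers}
Let $K_1\subseteq K_2$ be given by sparse access, with the simplices of $K_1$ numbered first, and let $\mu=|S_r^{K_2}|/|S_r^{K_1}|$. Then $\beta_r^{K_1,K_2}/|S_r^{K_1}|$ can be estimated to additive error $\eps$ with $(r+2)^{\Oh(\mu/\eps)}$ quantum queries and polylogarithmic gate overhead.
\end{theorem}

\paragraph{Comparison to existing work.}
The algorithms of~\cite{Hayakawa,Nghiem} build the persistent Laplacian as a Schur complement. They need one gap for a pseudoinverse and another for the resulting operator. The projector method of~\cite{McArdle} also depends on several gaps. Theorem~\ref{thm:pers} needs none. For fixed $r$ and $\eps$, it uses a constant number of queries whenever $\mu=\Oh(1)$.

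\subsubsection{The cost of dropping the gap}
\begin{theorem}[Quantum lower bound, see Section~\ref{sec:quantum}]\label{thm:quantum}
Without a promise on the gap, Problem~\ref{prob} requires the following number of quantum queries.
\begin{itemize}
\item \textnormal{(Sparse access)} $2^{\Omega(1/\sqrt\eps)}$ for all small $\eps$, even for $r=2$ and two-dimensional clique complexes of bounded degree with $2^{\Oh(1/\eps)}$ simplices.
\item \textnormal{(Membership access)} $2^{\Omega(\sqrt n)}$ for infinitely many $n$ and some $\eps=\Theta(n^{-5})$, even if $|S_r^K|=\binom n{r+1}$.
\end{itemize}
\end{theorem}

On the first family, \eqref{eq:source} would be polynomial in $1/\eps$. The bound applies to all algorithms, not only spectral ones. It does not follow from the existence of small gaps: graphs can have small gaps, yet their normalized Betti numbers are easy to estimate.

\subsubsection{An unconditional exponential advantage}
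\begin{theorem}[Exponential separation, see Section~\ref{sec:classical}]\label{thm:classical}
Problem~\ref{prob} has infinite families of instances with the following properties.
\begin{itemize}
\item \textnormal{(Sparse access)} The instances are two-dimensional clique complexes of bounded degree with $N$ triangles, $r=2$, $\gamma=\Omega(1/\log^2N)$ and $\eps=\Theta(1/\log N)$. A quantum algorithm uses $\Oh(\log^2N\log\log N)$ queries and $\operatorname{polylog}N$ gates. Every randomized algorithm needs $\Omega((N/\log N)^{1/4})$ queries.
\item \textnormal{(Membership access)} The instances have $|S_r^K|=\binom n{r+1}$, $\gamma\ge1/\poly(n)$ and $\eps=\Theta(n^{-5})$. A quantum algorithm takes time $\poly(n)$. Every randomized algorithm needs $2^{n/4-\Oh(\log n)}$ queries.
\end{itemize}
\end{theorem}

\paragraph{Comparison to existing work.}
The quantum upper bounds here follow from standard methods, and our contribution is the classical lower bounds. The speed-ups in~\cite{Nghiem} are measured against particular classical algorithms, whereas Theorem~\ref{thm:classical} covers all of them. In particular, the method of~\cite{AGSS} for general complexes cannot be replaced by one that is polynomial in $n$, $\kappa$ and $1/\eps$. The closest unconditional separation we know is due to Li, Liao and Yang~\cite{LLY}. It also uses a hidden binary subspace and exactly degenerate eigenvalues, but it concerns the adjacency spectral density of a graph rather than homology.

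\subsection{Conclusion, discussion and open problems}
A spectral gap is unnecessary for quantum algorithms at constant precision. At inverse-polynomial precision some promise is needed, and under the gap promise the quantum advantage in queries is exponential.

Two questions remain. First, for $r=2$ our bounds place the quantum query complexity between $2^{\Omega(1/\sqrt\eps)}$ and $2^{\Oh(1/\eps)}$, and we do not know the true exponent. We have not optimized the constants in Algorithm~\ref{alg}, which are far from practical. Second, our lower bounds are for oracle access. They do not decide whether Problem~\ref{prob} is DQC1-hard for the clique complex of an explicitly given graph.

\section{Preliminaries and related work}
Write $\varsigma(X)$ for the least nonzero singular value of $X$, and $\cnt(X,\eta)$ for the number of singular values that are at least $\eta$. By the min--max principle, $\cnt(X,\eta)$ cannot increase when we pass to a submatrix or compress to subspaces.

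\subsection{Block-encoding and quantum singular value transformation}
A \emph{block-encoding} of a rectangular matrix $X$ is a unitary having $X$ as the submatrix on efficiently recognizable sets of basis states. We use two standard facts.
\begin{itemize}
\item If $P$ is a real even polynomial with $|P|\le1$ on $[-1,1]$, then $\Oh(\deg P)$ calls to a block-encoding of $X$ and its inverse give a block-encoding of $P(\sqrt{X^\dagger X})$~\cite[Corollary 18]{GSLW}.
\item The acceptance probability of a unitary circuit can be estimated to additive error $\delta$, with probability $0.9$, using $\Oh(1/\delta)$ calls to it and its inverse~\cite{BHMT}.
\end{itemize}

\begin{lemma}[Rank estimation]\label{lem:rank}
Let $0<\eta<1$ and $0<\delta\le1/2$. Let $X$ be block-encoded, with $N$ columns and at most $\delta N$ singular values in $(0,\eta)$. Then $\dim\ker X/N$ can be estimated to error $3\delta$, with probability $0.9$, using $\Oh(\eta^{-1}\delta^{-1}\log(1/\delta))$ calls. If the column labels can only be sampled, then $\Oh(\delta^{-2})$ uniform samples and $\Oh(\eta^{-1}\delta^{-2}\log(1/\delta))$ calls suffice.
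\end{lemma}
\begin{proof}
We use the Chebyshev filter of Lin and Tong~\cite{LT},
\[
P(x)=T_j\Big(\frac{1+\eta^2-2x^2}{1-\eta^2}\Big)\Big/T_j\Big(\frac{1+\eta^2}{1-\eta^2}\Big).
\]
It satisfies $P(0)=1$ and $|P|\le1$ on $[-1,1]$. The denominator is at least $e^{2j\eta}/2$, so some $j=\Oh(\eta^{-1}\log(1/\delta))$ gives $P^2\le\delta$ on $[\eta,1]$. Apply the block-encoding of $P(\sqrt{X^\dagger X})$ to a uniformly random column label. The state stays in the encoded block with probability $\operatorname{Tr}P(\sqrt{X^\dagger X})^2/N$, which is within $2\delta$ of $\dim\ker X/N$. Estimate this probability to error $\delta$, either by amplitude estimation starting from $N^{-1/2}\sum_i\ket i\ket i$ or by sampling.
\end{proof}

\subsection{Algebraic topology}
Let $C_r^K$ be the real inner product space with the oriented $r$-simplices as an orthonormal basis. The boundary map is $\partial_r[v_0,\dots,v_r]=\sum_i(-1)^i[v_0,\dots,\hat v_i,\dots,v_r]$, with $\partial_0=0$. From $\beta_r=\dim\ker\partial_r-\rank\partial_{r+1}$ we get
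\begin{equation}\label{eq:betti}
\beta_r=\dim\ker\partial_r+\dim\ker\partial_{r+1}^\dagger-|S_r^K|.
\end{equation}
Since $\partial_r\partial_{r+1}=0$, the nonzero eigenvalues of $\Delta_r$ are the squared nonzero singular values of $\partial_r$ and $\partial_{r+1}$. For $K_1\subseteq K_2$, the persistent Betti number is
\begin{equation}\label{eq:persdef}
\beta_r^{K_1,K_2}=\dim\ker\partial_r^{K_1}-\dim\big(\im\partial_{r+1}^{K_2}\cap C_r^{K_1}\big).
\end{equation}

\section{Quantum algorithm for estimating Betti numbers without a gap}
\subsection{Block-encoding of normalized boundary operators}
Scaling the rows preserves the rank. It also permits a quantum-walk block-encoding, in the manner of Szegedy~\cite{Szegedy}, whose normalization does not involve the degrees.

\begin{lemma}\label{lem:block}
For a $k$-incidence matrix $A$, the matrix $\widehat A/\sqrt k$ can be block-encoded with $\Oh(1)$ sparse-access queries. The number of further gates is polylogarithmic in $k$, the dimensions and the inverse accuracy.
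\end{lemma}
\begin{proof}
Let row $i$ have $d_i$ nonzero entries. Let $U_{\rm row}$ map $\ket{{\rm row},i,0}$ to $d_i^{-1/2}\sum_{a=1}^{d_i}\ket{{\rm row},i,a}$, leaving it fixed if $d_i=0$. Let $U_{\rm col}$ map $\ket{{\rm col},j,0}$ to $k^{-1/2}\sum_{b=1}^k\ket{{\rm col},j,b}$. Whenever $\ket{{\rm row},i,a}$ and $\ket{{\rm col},j,b}$ name the same nonzero entry, let $V$ exchange them and multiply by $A_{ij}$. Let $V$ fix all other basis states. Each of these unitaries costs $\Oh(1)$ queries. The entry of $U_{\rm row}^\dagger VU_{\rm col}$ between $\ket{{\rm row},i,0}$ and $\ket{{\rm col},j,0}$ is $\widehat A_{ij}/\sqrt k$.
\end{proof}

\subsection{Estimating (normalized) Betti numbers}\label{sec:betti}
\begin{proof}[Proof of Theorem~\ref{thm:betti}]
In Algorithm~\ref{alg}, both $X_1$ and $X_2$ have $N=|S_r^K|$ columns. By Lemma~\ref{lem:count}, each has at most $14N/\ell\le\eps N/6$ singular values in $(0,\eta)$. Apply Lemma~\ref{lem:rank} with $\delta=\eps/6$. With probability at least $0.8$, both $\nu_i$ have error at most $\eps/2$. The matrices $X_1$ and $X_2$ have the same nullities as $\partial_r$ and $\partial_{r+1}^\dagger$, so the output is correct by \eqref{eq:betti}. The number of calls to Lemma~\ref{lem:block} is $k^{2\ell+3}\poly(1/\eps)=(r+2)^{\Oh(1/\eps)}$.

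Under membership access, label simplices by their indicator strings, and order faces and cofaces by the vertex removed or added. A sparse-access query then costs $\Oh(n)$ membership queries and $\poly(n)$ gates. Now use the sampling form of Lemma~\ref{lem:rank}.
\end{proof}

\begin{remark}[Known gap]\label{rem:gap}
Suppose we know that the gap is at least $\gamma$ and that $\|\partial_r\|,\|\partial_{r+1}\|\le\Lambda$. Every row has length at most $\Lambda$, so $\varsigma(X_i)\ge\sqrt{\gamma/(r+2)}/\Lambda$. Taking this value as $\eta$ gives a bound of the usual type~\cite{Berry,McArdle}, namely
\[
\Oh\Big(\Lambda\sqrt{(r+2)/\gamma}\;\eps^{-1}\log(1/\eps)\Big)
\]
sparse-access queries. Under membership access $\Lambda\le\sqrt n$, and the cost is $\poly(n,1/\gamma,1/\eps)$.
\end{remark}

\subsection{Estimating (normalized) persistent Betti numbers}\label{sec:pers}
\begin{proof}[Proof of Theorem~\ref{thm:pers}]
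Let $\Pi$ project onto the $r$-simplices outside $K_1$. The kernel of $\Pi$ on $\im\partial_{r+1}^{K_2}$ is the intersection in \eqref{eq:persdef}. This gives the familiar rank formula
\begin{equation}
\beta_r^{K_1,K_2}=\dim\ker\partial_r^{K_1}-\rank\partial_{r+1}^{K_2}+\rank\big(\Pi\partial_{r+1}^{K_2}\big).
\end{equation}
All three matrices are $(r+2)$-incidence matrices, and each has one side of length at most $|S_r^{K_2}|$. The row normalization of the third is $\Pi$ times that of the second, so Lemma~\ref{lem:block} block-encodes all three. Apply Lemmas~\ref{lem:count} and~\ref{lem:rank} on that side, with $\delta=\eps/(9\mu)$ and $\ell=\lceil14/\delta\rceil$. With probability at least $0.7$, every term is obtained to within $\eps|S_r^{K_1}|/3$. The cost is $(r+2)^{\Oh(\mu/\eps)}$.
\end{proof}

\section{Lower bounds for estimating Betti numbers}
\subsection{From sign matrices to simplicial complexes}
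A \emph{sign family} of size $M$ is a set of $\{0,\pm1\}$ matrices with a common support of $M$ entries, between one and four in each row and column. A \emph{sign query} returns one entry. We prove our lower bounds for the nullity of such matrices, and transfer them to complexes by the next two lemmas. Encodings of linear systems in two-dimensional complexes appear earlier in~\cite{EP,DKPZ}, and the first lemma is of that kind.

\begin{lemma}[Bounded-degree realization]\label{lem:sparse}
To each $A$ in a sign family of size $M$ one can assign a two-dimensional clique complex of bounded degree with
\[
\beta_2=\dim\ker A,\qquad \gamma=\Omega\big(\min\{1,\varsigma(A)\}^2\big),
\]
where $\gamma$ is the gap of $\Delta_2$. The number of simplices in each dimension is $\Theta(M)$ and does not depend on $A$. A sparse-access query costs $\Oh(1)$ sign queries.
\end{lemma}
\begin{proof}
For $h=1,\dots,4$, remove the interiors of $h$ vertex-disjoint triangles from a fixed triangulated sphere, and subdivide barycentrically. The result is a connected oriented surface and a clique complex. Its boundary is an induced subcomplex consisting of $h$ hexagons.

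Take disjoint oriented hexagons $c_i$, one for each row of $A$. For each column $j$ with $h$ nonzero entries, take a copy $P_j$ of the surface with $h$ holes. Glue its boundary hexagons to the $c_i$ with $A_{ij}\ne0$, choosing directions so that its fundamental chain satisfies $\partial_2[P_j]=\sum_iA_{ij}c_i$. The degrees are bounded. The simplices can be numbered independently of the signs, and each query depends on $\Oh(1)$ signs. A clique containing an interior vertex of $P_j$ lies in $P_j$. Any other clique is a vertex or edge of a hexagon. So we have a clique complex.

Write a $2$-chain as $z=\sum_jx_j[P_j]+y$, with $y$ orthogonal to every $[P_j]$. A chain on $P_j$ whose boundary vanishes on all interior edges is a multiple of $[P_j]$. There are only four surface types, so the interior-edge part of $\partial_2z$ has norm $\Omega(\|y\|)$. The hexagon part differs from $\sum_i(Ax)_ic_i$ by $\Oh(\|y\|)$. Hence
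\[
\|y\|+\|Ax\|=\Oh(\|\partial_2z\|).
\]
Thus $z$ is a cycle exactly when $y=0$ and $Ax=0$. Moreover, the distance from $z$ to $\ker\partial_2$ is $\Oh(\|y\|+\|Ax\|/\varsigma(A))$. Since $\Delta_2=\partial_2^\dagger\partial_2$, both claims follow.
\end{proof}

\begin{lemma}[Dense realization]\label{lem:dense}
For each sign family of sufficiently large size $M$ there are $n=\log_2M+\Oh(\log\log M)$ and $r$ with $\binom n{r+1}=\Theta(Mn^4)$ such that the following holds. To each $A$ in the family one can assign a complex on $n$ vertices with
\[
|S_r^K|=\binom n{r+1},\qquad\beta_r=\dim\ker A,\qquad\gamma\ge\min\{1,\varsigma(A)\}^2/\poly(n).
\]
A membership query depends on at most one sign of $A$, whose position is known.
\end{lemma}
\begin{proof}
See Appendix~\ref{app:dense}.
\end{proof}

\begin{remark}[Dependence on $\eps$ at constant gap]\label{rem:eps}
Apply Lemma~\ref{lem:sparse} to a direct sum of $m$ blocks $\left(\begin{smallmatrix}1&1\\1&\pm1\end{smallmatrix}\right)$. Then $\gamma$ and $\Lambda$ are of order one, and $\beta_2$ counts the blocks with a plus sign. An estimate with a suitable $\eps=\Theta(1/m)$ reveals the parity of $m$ bits, which takes $\Omega(m)$ quantum queries~\cite{BBCMW}. So $\Omega(1/\eps)$ queries are necessary.
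\end{remark}

Below, $\Had_c$ denotes $\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)$ acting on the $c$-th factor of $(\mathbb R^2)^{\otimes t}$, and $\Had=\Had_1\cdots\Had_t$.

\subsection{Quantum lower bound without a gap}\label{sec:quantum}
Let $d$ be large, and set $t=d^2$, $R=16^t$ and $Q=32^t$. Let $\mathcal C$ be the set of subcubes of $\{0,1\}^t$ obtained by fixing at most $d$ coordinates, so $|\mathcal C|\le3^t$. Let $e(x)\in\{0,1\}$ be the parity of $x$. For $a\in\{0,\dots,R-1\}^{\mathcal C}$ and $b\in\{0,1\}$, define
\begin{equation}
F_{a,b}(x)=\sum_{C\in\mathcal C:\,x\in C}a_C+b\,e(x).
\end{equation}
Each point lies in at most $2^t$ subcubes, so $0\le F_{a,b}<Q$. The sum over $C$ is a real polynomial of degree at most $d$, and its large coefficients mask the parity term. We show that a nullity detects $b$, while quantum queries do not.

\subsubsection{Detecting the parity term with a nullity}
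The next lemma uses the fact that multiplication by parity exchanges low and high degrees, as in Smolensky's circuit lower bound~\cite{Smolensky}.

\begin{lemma}\label{lem:parity}
There is a sign family $\{A_F\}$ of size $\Theta(t2^t)$, in which each sign is either constant or one bit of one value of $F$, such that for $F=F_{a,b}$,
\[
\dim\ker A_F\ge2^t/8\quad\text{if }b=0,\qquad\dim\ker A_F=0\quad\text{if }b=1.
\]
\end{lemma}
\begin{proof}
Identify bit strings with subsets of $[t]$, and let $\mathcal L=\{S:|S|<(t-d)/2\}$. Since $d=\sqrt t$, the central limit theorem gives $|\mathcal L|/2^t\to0.158\ldots>1/8$. Write
\[
\widetilde F(x)=2F(x)-Q+1=\sum_{j<5t}s_j(x)2^j,
\]
where $s_j(x)=\pm1$ encodes the $j$-th bit of $F(x)$. Let $A_F$ be the coefficient matrix of the following homogeneous system.
\begin{enumerate}
\item Take variables $z_S$, and impose $z_S=0$ for $S\notin\mathcal L$.
\item Compute $y=\Had z$, with one layer of new variables for each $\Had_c$.
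\item For each $x$, let $y_0$ be the variable $y(x)$. Impose $w_0=0$ and, for $0\le j<5t$,
\[
y_j'=y_j,\qquad y_{j+1}=y_j+y_j',\qquad w_{j+1}=w_j+s_j(x)y_j.
\]
Then $w(x):=w_{5t}$ equals $\widetilde F(x)y(x)$.
\item Compute $\Had w$ in layers, and impose $(\Had w)_{S'}=0$ whenever $[t]\setminus S'\in\mathcal L$.
\end{enumerate}
Each equation has at most three variables, and each variable occurs in at most four equations. All variables are determined by $(z_S)_{S\in\mathcal L}$. Hence $\ker A_F$ is isomorphic to the kernel of the $|\mathcal L|\times|\mathcal L|$ matrix with entries
\[
\sum_x\widetilde F(x)\chi_{S\triangle S'}(x),\qquad\text{where }\chi_S(x)=(-1)^{\sum_{i\in S}x_i}.
\]
Here $|S\triangle S'|\ge|S'|-|S|>d$. Also $\widetilde F$ equals $-b\chi_{[t]}$ plus a polynomial of degree at most $d$. So the entry is $-b2^t$ if $S'=[t]\setminus S$, and zero otherwise. The matrix vanishes for $b=0$ and is invertible for $b=1$.
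\end{proof}

\subsubsection{Hiding the parity term from quantum queries}
For $\theta\in\mathbb R/\mathbb Z$, let $|\theta|$ be its distance from $0$, and use $\|\cdot\|_\infty$ accordingly. For $\xi:\{0,1\}^t\to\mathbb R/\mathbb Z$, let $G\xi=(\sum_{x\in C}\xi(x))_{C\in\mathcal C}$. The next lemma is a robust form of the usual recursion for the distance of Reed--Muller codes. It holds for all $t\ge0$ and $d\ge-1$.

\begin{lemma}\label{lem:decode}
If $\xi$ has fewer than $2^{d+1}$ nonzero values and $\|G\xi\|_\infty\le\alpha$, then $\|\xi\|_\infty\le2^t\alpha$.
\end{lemma}
\begin{proof}
We induct on $t$. If $d=-1$ then $\xi=0$, and the case $t=0$, $d\ge0$ is immediate. Otherwise let $\xi_0,\xi_1$ be the restrictions of $\xi$ to $x_t=0$ and $x_t=1$. One of them, say $\xi_0$, has fewer than $2^d$ nonzero values, so it satisfies the hypothesis for $(t-1,d-1)$. The sum $\xi_0+\xi_1$ satisfies it for $(t-1,d)$. Both are therefore bounded by $2^{t-1}\alpha$, and $\xi_1$ is bounded by $2^t\alpha$.
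\end{proof}

\begin{lemma}\label{lem:hide}
For uniformly random $a$, any quantum algorithm making $T<2^d$ queries has acceptance probabilities on $F_{a,0}$ and $F_{a,1}$ that differ by $o(1)$ as $d\to\infty$.
\end{lemma}
\begin{proof}
We purify the random oracle and pass to the Fourier basis, following Zhandry~\cite{Zhandry}. We then find a unitary on the purifying register alone that nearly maps one final state to the other.

\emph{Purification.} Let $\mathbb T=Q^{-1}\mathbb Z/\mathbb Z$. Up to a Fourier transform, a query that adds $F(x)$ modulo $Q$ is the map $\ket{x,\theta}\mapsto\exp(2\pi i\theta F(x))\ket{x,\theta}$ with $\theta\in\mathbb T$. This form also covers controlled and inverse queries. Hold $a$ in a register with basis $\mathbb Z_Q^{\mathcal C}$, initially in the uniform superposition over $\{0,\dots,R-1\}^{\mathcal C}$. Use the Fourier basis $\ket s\propto\sum_a\exp(2\pi i\langle s,a\rangle)\ket a$, for $s\in\mathbb T^{\mathcal C}$. A query then acts as
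\[
O_b\ket{x,\theta}\ket s=\exp\big(2\pi i\,b\,\theta e(x)\big)\ket{x,\theta}\ket{s+G(\theta\mathbf 1_x)},
\]
where $\mathbf 1_x$ is the indicator function of $x$.

\emph{Truncation.} Let $\rho=4^{-t}$, so that $\rho Q$ is an integer. Summing a geometric series shows that a coordinate of the initial state equals $j/Q$, for $0<|j|\le Q/2$, with probability at most $Q/(4Rj^2)$. Its distance from $0$ thus exceeds $\rho$ with probability at most $1/(2R\rho)\le4^{-t}$. There are at most $3^t$ coordinates. So projecting the initial state onto $\|s\|_\infty\le\rho$ changes it by $o(1)$ in norm, and we work with the projected state.

Let $\Omega_i$ be the set of $s$ such that $\|s-G\vartheta\|_\infty\le\rho$ for some $\vartheta:\{0,1\}^t\to\mathbb T$ with at most $i$ nonzero values. After $i$ queries the state is supported on $\Omega_i$, for either value of $b$.

\emph{Comparison.} For each $s\in\Omega_T$ fix such a function $\vartheta_s$ with at most $T$ nonzero values, taking $\vartheta_s=0$ on $\Omega_0$. Define
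\[
W\ket s=\exp(2\pi i\langle\vartheta_s,e\rangle)\ket s\quad(s\in\Omega_T),
\]
and let $W$ fix the other basis states. Take $s\in\Omega_{T-1}$ and $s'=s+G(\theta\mathbf 1_x)\in\Omega_T$. Both $WO_0$ and $O_1W$ send $\ket{x,\theta}\ket s$ to $\ket{x,\theta}\ket{s'}$ times a phase. The ratio of the two phases is $\exp(2\pi i\langle\xi,e\rangle)$, where
\[
\xi=\vartheta_{s'}-\vartheta_s-\theta\mathbf 1_x.
\]
This function has at most $2T+1<2^{d+1}$ nonzero values. Also $G\xi=(G\vartheta_{s'}-s')-(G\vartheta_s-s)$, so $\|G\xi\|_\infty\le2\rho$. Lemma~\ref{lem:decode} gives
\[
|\langle\xi,e\rangle|\le2^{d+1}\cdot2^{t+1}\rho=2^{d+2-t}.
\]
Distinct basis states have distinct images. Hence $WO_0-O_1W$ has norm at most $8\pi2^{d-t}$ on states supported on $\Omega_{T-1}$.

The unitary $W$ fixes the projected initial state and commutes with the gates of the algorithm. Telescoping over the queries, the final states satisfy
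\[
\|W\Psi_0-\Psi_1\|\le8\pi T2^{d-t}\le8\pi2^{2d-d^2}=o(1).
\]
Since $W$ does not affect the measurement made by the algorithm, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quantum}]
A sign query to $A_F$ costs two queries to $F$. By Lemmas~\ref{lem:parity} and~\ref{lem:hide}, distinguishing nullity $0$ from nullity at least $2^t/8$ takes $\Omega(2^d)$ quantum sign queries.

Lemma~\ref{lem:sparse} yields complexes with $\Theta(t2^t)$ simplices in which $\beta_2/|S_2^K|$ is either $0$ or at least $c/d^2$, for a constant $c>0$. Given $\eps$, take the largest $d$ with $c/d^2>2\eps$. Then $d=\Theta(1/\sqrt\eps)$, which proves the first claim. Lemma~\ref{lem:dense} yields complexes on $n=t+\Oh(\log t)$ vertices whose normalized Betti number is $0$ or $\Omega(n^{-5})$, which proves the second.
\end{proof}

\subsection{Classical lower bound with a gap}\label{sec:classical}
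A large exact kernel calls for an operator identity that holds exactly on the whole space. We use two reflections that either commute or anticommute. They are hidden by a random linear change of variables, in the spirit of Simon's problem~\cite{Simon} and of the extremal Forrelation instances of Girish and Servedio~\cite{GS}.

Let $t\ge4$ be even, and write points of $\mathbb F_2^t$ as $(x_1,u,v)$, with $u\in\mathbb F_2^{t/2}$ and $v\in\mathbb F_2^{t/2-1}$. Choose uniformly random Boolean functions $\phi(u)$ and $\psi(v)$, and a uniformly random $L\in GL_t(\mathbb F_2)$. For $b\in\{0,1\}$, set
\begin{equation}
f_0=x_1+\phi(u),\qquad g_0=bx_1+\psi(v),\qquad f=f_0\circ L,\qquad g=g_0\circ L^{-\top}.
\end{equation}
Let $D_f$ be the diagonal matrix with entries $(-1)^{f(x)}$, and let $H=2^{-t/2}\Had$.

\begin{lemma}\label{lem:commute}
We always have $(HD_gHD_f)^2=(-1)^bI$. A randomized algorithm needs $\Omega(2^{t/4})$ queries to $f$ and $g$ to determine $b$.
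\end{lemma}
\begin{proof}
In terms of the Pauli matrices $X$ and $Z$,
\[
D_{f_0}=Z\otimes D_\phi\otimes I,\qquad HD_{g_0}H=X^b\otimes I\otimes H'D_\psi H',
\]
where $H'$ is the normalized Hadamard transform on $v$. These involutions commute if $b=0$ and anticommute if $b=1$. Let $P\ket x=\ket{Lx}$ and $P'\ket x=\ket{L^{-\top}x}$, so that $P'H=HP$. Then $D_f=P^{-1}D_{f_0}P$ and $HD_gH=P^{-1}HD_{g_0}HP$. This proves the identity.

Fix a deterministic algorithm making $T$ distinct queries. A \emph{collision} is a pair of $f$-queries whose images under $L$ have the same $u$, or a pair of $g$-queries whose images under $L^{-\top}$ have the same $v$. Until a collision occurs, each answer involves a fresh value of $\phi$ or $\psi$ and is uniform. So, for either $b$, the run can be coupled until the first collision with an ideal run whose answers are independent uniform bits.

In the ideal run the queries are independent of $L$. For $z\neq0$, each of $Lz$ and $L^{-\top}z$ is a uniform nonzero vector, so each pair of queries collides with probability at most $2^{1-t/2}$. Both transcript distributions are therefore within total variation distance $T^22^{-t/2}$ of the ideal one. Averaging over the coins of a randomized algorithm completes the proof.
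\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classical}]
We unroll the identity along a cyclic clock, pairing Hadamard gates so that all entries are integers. Write $(HD_gHD_f)^2=W_{2t}\cdots W_1$, where each factor is an orthogonal matrix
\[
W_j=\tfrac12\Had_{c_j'}\Had_{c_j}E_j=\Had_{c_j'}^{-1}\Had_{c_j}E_j,\qquad E_j\in\{I,D_f,D_g\}.
\]
For $z=(z_j)_{j\in\mathbb Z_{2t}}$ with $z_j\in\mathbb R^{2^t}$, define
\begin{equation}
(Az)_j=\Had_{c_j'}z_{j+1}-\Had_{c_j}E_jz_j.
\end{equation}
Every row and column of $A$ has four entries $\pm1$, in fixed positions. These matrices form a sign family of size $8t2^t$, and a sign query costs at most one query to $f$ or $g$.

Define the orthogonal map $\mathcal W$ by $(\mathcal Wz)_{j+1}=W_jz_j$. Then $\|Az\|=\sqrt2\,\|(I-\mathcal W)z\|$, and $\mathcal W^{2t}=(-1)^bI$ by Lemma~\ref{lem:commute}. The eigenvalues of $\mathcal W$ are thus $4t$-th roots of unity, so $\varsigma(A)=\Omega(1/t)$. A kernel vector is determined by $z_1$, subject only to $z_1=(-1)^bz_1$. Hence $\dim\ker A$ is $2^t$ for $b=0$ and $0$ for $b=1$.

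Lemma~\ref{lem:sparse} gives complexes with $N=\Theta(t2^t)$ triangles, $\gamma=\Omega(t^{-2})$, and normalized Betti number $0$ or $\Theta(1/t)$. Lemma~\ref{lem:dense} gives complexes with $n=t+\Oh(\log t)$ vertices, $\gamma\ge1/\poly(n)$, and normalized Betti number $0$ or $\Theta(n^{-5})$. In each case let $\eps$ be one third of the nonzero value. An estimate then determines $b$, so it takes $\Omega(2^{t/4})$ classical queries. The quantum bounds follow from Remark~\ref{rem:gap}.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:count}}\label{app:count}
Delete the zero rows, and let $d_i$ be the number of nonzero entries in row $i$. By Cauchy--Schwarz in each column,
\[
\|\widehat A^\top u\|^2\le k\sum_j\sum_{i:A_{ij}\ne0}u_i^2/d_i=k\|u\|^2.
\]
It remains to bound $\rank A-\cnt(\widehat A,k^{-2\ell-2})$ by both $14m'/\ell$ and $14m/\ell$.

\paragraph{Rows of small degree.}
This step is L\"uck's determinant argument~\cite{Lueck}, applied to a basis of columns. Let $B$ consist of some rows of $A$, all with $d_i\le k^{2\ell}$, and let $\varrho=\rank B$. Choose $\varrho$ independent columns of $B$. Let $\Gamma$ be their Gram matrix, with eigenvalues $\lambda_i$. Then $\det\Gamma$ is a positive integer, and Hadamard's inequality gives $\det(I+\Gamma)\le(k+1)^\varrho\le k^{2\varrho}$. Hence
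\[
\prod_i(1+1/\lambda_i)=\det(I+\Gamma)/\det\Gamma\le k^{2\varrho}.
\]
At most $\varrho/\ell$ of the $\lambda_i$ can therefore be below $k^{-2\ell}$, so $\cnt(B,k^{-\ell})\ge\varrho-\varrho/\ell$. Normalization divides each row by at most $k^\ell$. We conclude that
\begin{equation}\label{eq:light}
\cnt(\widehat B,k^{-2\ell})\ge(1-1/\ell)\rank B.
\end{equation}

\paragraph{The bound in terms of $m'$.}
The matrix $A$ has at most $km'$ nonzero entries. So at most $km'/k^{2\ell}\le m'/\ell$ rows have $d_i>k^{2\ell}$. Deleting them lowers the rank by at most $m'/\ell$. Applying \eqref{eq:light} to the other rows gives $\rank A-\cnt(\widehat A,k^{-2\ell})\le2m'/\ell$.

\paragraph{Choosing a degree threshold.}
For the bound in terms of $m$, the rows of large degree may be too numerous to delete. Given a threshold $D$, call a row \emph{light} if $d_i\le D$. Call a column \emph{touched} if it is nonzero in some light row. Call a row \emph{heavy} if $d_i>kD$ and at least half of its nonzero entries are in untouched columns. All other rows are \emph{exceptional}.

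The touched columns contain at most $k\sum_{d_i\le D}d_i$ nonzero entries. An exceptional row with $d_i>kD$ uses more than $kD/2$ of them. So the number of exceptional rows is at most
\[
|\{i:D<d_i\le kD\}|+2\sum_{i:\,d_i\le D}d_i/D.
\]
Sum this over $D=k^\ell,k^{\ell+1},\dots,k^{2\ell-1}$. Each row contributes at most $1$ to the first terms, and at most $2(1+k^{-1}+k^{-2}+\cdots)\le4$ to the second. Hence one of these thresholds leaves at most $5m/\ell$ exceptional rows. Fix it, and let $h$ be the number of heavy rows.

Restrict $\widehat A$ to the light and heavy rows, and split the columns into touched and untouched. The result has the form $\left(\begin{smallmatrix}X&0\\Z&Y\end{smallmatrix}\right)$, and
\begin{equation}\label{eq:rankupper}
\rank A\le\rank X+h+5m/\ell.
\end{equation}

\paragraph{Heavy rows are nearly orthogonal.}
This step resembles the rank bounds for design matrices~\cite{BDWY}. The diagonal entries of $YY^\top$ are at least $1/2$. Let $E$ be its off-diagonal part. Row $i$ shares a column with at most $kd_i$ other rows, and it shares only one column with each. For each such heavy row $i'$ we have $E_{ii'}^2\le1/(d_id_{i'})\le1/(d_ikD)$. Thus $\|E\|_F^2\le m/D$, and $E$ has at most $16m/D$ eigenvalues below $-1/4$. Since $D\ge2^\ell\ge2\ell$ and $YY^\top\succeq I/2+E$,
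\begin{equation}\label{eq:heavy}
\cnt(Y,1/2)\ge h-8m/\ell.
\end{equation}

\paragraph{Conclusion.}
Compress $X$ to its left and right singular vectors with singular value at least $k^{-2\ell}$, and $Y$ to those with singular value at least $1/2$. The block matrix becomes a square matrix $\left(\begin{smallmatrix}X_0&0\\Z_0&Y_0\end{smallmatrix}\right)$ with $\|X_0^{-1}\|\le k^{2\ell}$, $\|Y_0^{-1}\|\le2$ and $\|Z_0\|\le\sqrt k$. Its inverse has norm at most
\[
\max\{\|X_0^{-1}\|,\|Y_0^{-1}\|\}+\|Y_0^{-1}Z_0X_0^{-1}\|\le(1+2\sqrt k)k^{2\ell}\le k^{2\ell+2}.
\]
By \eqref{eq:light} and \eqref{eq:heavy},
\[
\cnt(\widehat A,k^{-2\ell-2})\ge\cnt(X,k^{-2\ell})+\cnt(Y,1/2)\ge\rank X+h-9m/\ell.
\]
Subtracting this from \eqref{eq:rankupper} gives the bound $14m/\ell$.\qed

\section{Proof of Lemma~\ref{lem:dense}}\label{app:dense}
Let $B=A^\top$. We draw the support of $B$ inside the boundary operator of a simplex, replacing each entry by a path, and then remove all unwanted rows by coning.

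Let $q$ be the least positive integer with $V:=\binom{2q+1}q\ge Mq^4$, so that $V=\Theta(Mq^4)$. Set $n=2q+2$ and $r=q-1$. These parameters have the stated sizes. Let $\mathcal G$ be the inclusion graph on the $q$-subsets and $(q+1)$-subsets of $[2q+1]$. It is bipartite and $(q+1)$-regular, and distance in it is the size of the symmetric difference. The sphere of radius $h$ about any vertex has
\[
b_h=\binom{q+1}{\lceil h/2\rceil}\binom q{\lfloor h/2\rfloor}
\]
elements. The permutations of $[2q+1]$ that fix the centre act transitively on this sphere.

\paragraph{Routing the entries.}
Choose, independently and uniformly, a $q$-set $\sigma_i$ for each row of $B$, a $(q+1)$-set $\tau_j$ for each column, and an ordering of $[2q+1]$ for each entry $(i,j)$ of the support. Call the entry \emph{regular} if $p=|\sigma_i\setminus\tau_j|$ lies in $[2,3q/4]$. A regular entry receives two shortest paths from $\tau_j$ to $\sigma_i$. The first alternately deletes an element of $\tau_j\setminus\sigma_i$ and inserts an element of $\sigma_i\setminus\tau_j$, following the ordering. The second is the same, except that the first two insertions are exchanged.

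Two regular entries \emph{clash} if a vertex on a path of one is equal or adjacent to a vertex on a path of the other. If the entries share a row or column, their common endpoint is ignored here. The bad events are irregular entries and clashes. We bound their probabilities in turn.
\begin{itemize}
\item The variable $p$ is hypergeometric with mean $q^2/(2q+1)$. So an entry is irregular with probability $2^{-\Omega(q)}$.
\item Entries in different rows and different columns are independent. The paths of one have $\Oh(q^2)$ vertices within distance one. Each of the $\Oh(q)$ path vertices of the other is uniform in its layer, given that it exists. They clash with probability $\Oh(q^3/V)$.
\item Suppose two entries share an endpoint $w$, and condition on $w$. Their paths are then independent. A path vertex at distance $h$ from $w$ is uniform on that sphere, given that it exists. In a clash, a vertex of one entry at some distance $h\ge1$ either equals a vertex of the other, or is adjacent to a vertex of the other at distance $h+1$. A vertex at distance $h+1$ has at most $h+1$ neighbours at distance $h$. The probability is therefore
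\[
\sum_{1\le h\le3q/2+1}\Oh(h/b_h)=\Oh(1/q),
\]
since $b_h=\Theta(q^h)$ for $h\le3$ and $b_h=\Omega(q^4)$ in the rest of the range.
\end{itemize}
Each bad event depends on at most six of the independent choices. The bad events that depend on any one choice have total probability $\Oh(1/q+Mq^3/V)=\Oh(1/q)$. The asymmetric Lov\'asz local lemma~\cite{MR} says that all bad events can be avoided if each has probability at most $1/8$ and its neighbours in the dependency graph have total probability at most $1/4$. For large $M$ we may therefore fix an outcome with no bad event. This outcome depends only on the support of $B$.

\paragraph{Choosing the signs.}
Select one of the two paths for each entry. Let $\mathcal R$ and $\mathcal T$ be the $q$-sets and $(q+1)$-sets on the selected paths. Shortest paths are induced and there are no clashes, so the only edges of $\mathcal G$ between $\mathcal R$ and $\mathcal T$ are the path edges. Let $B'$ be the $\mathcal R\times\mathcal T$ submatrix of the boundary operator of the full simplex.

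The interior of a path $\tau_j,\sigma^1,\tau^1,\dots,\sigma^p,\tau^p,\sigma_i$ contributes a $p\times p$ bidiagonal block with entries $\pm1$. Its inverse has entries in $\{0,\pm1\}$, and hence norm at most $q$. Take the Schur complement of all these blocks in $B'$. It has the same support as $B$. Its $(i,j)$ entry is the coefficient of $\sigma_i$ in the boundary of the unique chain $\tau_j\pm\tau^1\pm\dots\pm\tau^p$ whose boundary vanishes on $\sigma^1,\dots,\sigma^p$.

Each oriented term of this chain arises from the previous one by overwriting the deleted vertex with the inserted vertex and changing the sign. Exchanging the first two insertions transposes two vertices in the last term. So the two paths give opposite values $\pm1$, and we select the one that gives $B_{ij}$. The Schur complement is then exactly $B$.

\paragraph{The complex.}
On the vertex set $\{0\}\cup[2q+1]$, let $K$ consist of all sets of size at most $q$, the sets in $\mathcal T$, and the cones $\{0\}\cup\sigma$ over all $q$-sets $\sigma\subseteq[2q+1]$ outside $\mathcal R$. Every possible $r$-simplex is present. Since there are no clashes, the membership of any set depends on at most one sign.

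Let $\Pi$ restrict an $r$-chain to the simplices that avoid $0$. It maps $\ker\partial_r$ isomorphically onto $\mathbb R^V$. Indeed, it is onto because $\Pi\partial_{r+1}(\{0\}\cup\sigma)=\sigma$. It is injective because a cycle supported on simplices containing $0$ must vanish, as one sees on the faces opposite $0$. Consequently $\beta_r=\dim\coker(\Pi\partial_{r+1})$. Also $\Pi\partial_{r+1}$ and $\partial_{r+1}$ have the same kernel, so $\varsigma(\partial_{r+1})\ge\varsigma(\Pi\partial_{r+1})$. Listing $\mathcal R$ and $\mathcal T$ first, we have
\[
\Pi\partial_{r+1}=\begin{pmatrix}B'&0\\ *&I\end{pmatrix}.
\]

\paragraph{Conclusion.}
Suppose a matrix $X$ has an invertible block $Y$ with Schur complement $S$. Block elimination writes $X=U_1(S\oplus Y)U_2$ with $\|U_1^{-1}\|,\|U_2^{-1}\|\le1+\|X\|\|Y^{-1}\|$. Hence $\dim\coker X=\dim\coker S$, and
\[
\varsigma(X)\ge\frac{\min\{\varsigma(S),\|Y^{-1}\|^{-1}\}}{(1+\|X\|\|Y^{-1}\|)^2}.
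\]
Apply this twice, passing from $\Pi\partial_{r+1}$ to $B'$ and from $B'$ to $B$. All the norms involved are at most $n$. We obtain $\beta_r=\dim\coker B=\dim\ker A$ and $\varsigma(\partial_{r+1})\ge\min\{1,\varsigma(A)\}/\poly(n)$. Finally, $\partial_r$ is the boundary operator of the full simplex on $n$ vertices, whose nonzero singular values all equal $\sqrt n$. This gives the stated gap.\qed

\end{document}
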